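\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\na}{\nabla}
\newcommand{\dd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\one}{\mathbf 1}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\title[A direct proof of the Kenig--Merle theorem]{Energy trapping on hyperboloids and a direct proof of the Kenig--Merle theorem for the energy critical focusing wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}\label{s:1}

The subject of this paper is the Cauchy problem
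\begin{equation}\tag{CP}
\begin{cases}
\dd_t^2u-\Delta u=|u|^{\frac4{N-2}}u, & (x,t)\in\R^N\times\R,\\
(u,\dd_tu)|_{t=0}=(u_0,u_1)\in\dot H^1(\R^N)\times L^2(\R^N),
\end{cases}
\end{equation}
for real valued $u$ and $3\le N\le5$. With $2^*=\frac{2N}{N-2}$, its conserved energy is
\[
E\bigl((u_0,u_1)\bigr)=\int\frac12u_1^2+\frac12|\na u_0|^2-\frac1{2^*}|u_0|^{2^*}.
\]
The problem is locally well posed, and small solutions scatter (\cite{Pe}, \cite{GSV}, \cite{SS2}).

\medbreak

When the sign of the non-linearity is reversed, all solutions are global, by the work of Struwe \cite{St}, Grillakis \cite{Gr} and Shatah--Struwe \cite{SS1}, \cite{SS2}. They also scatter, by the work of Bahouri--Shatah \cite{BS} and Bahouri--G\'erard \cite{BG}; see also \cite{Na}, \cite{Tao}. The method is direct. The dilation identity shows that the potential energy becomes small in light cones, and Strichartz estimates turn this smallness into a space-time bound.

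\medbreak

For (CP) itself there are solutions which blow up (Levine \cite{Le}), and there is the stationary solution
\[
W(x)=\Bigl(1+\frac{|x|^2}{N(N-2)}\Bigr)^{-\frac{N-2}2},
\]
whose potential energy does not decay. Kenig and Merle \cite{KM} determined what happens below the energy of $W$.

\begin{thm}[Kenig--Merle]\label{t:main}
Let $3\le N\le5$, let $(u_0,u_1)\in\dot H^1\times L^2$ satisfy $E((u_0,u_1))<E((W,0))$, and let $u$ be the solution of $(\mathrm{CP})$ on its maximal interval $(-T_-,T_+)$.
\begin{enumerate}[i$)$]
\item If $\int|\na u_0|^2<\int|\na W|^2$, then $T_-=T_+=+\infty$ and $u\in L^{\frac{2(N+1)}{N-2}}(\R^N\times\R)$.
\item If $\int|\na u_0|^2>\int|\na W|^2$, then $T_-$ and $T_+$ are both finite.
\end{enumerate}
\end{thm}

The proof of i) in \cite{KM} extracts a minimal counterexample from the profile decomposition of \cite{BG}. It shows by Lorentz transformations that this solution has zero momentum, and then excludes it by a rigidity theorem which ends with unique continuation for a degenerate elliptic equation. The later arguments known to us which contain or extend i) also rest on profile decompositions; see \cite{DKM1}, \cite{DKM2}, \cite{DJKM}, and \cite{IMN} for the Klein--Gordon equation.

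\medbreak

Here we show that the direct method of the defocusing case proves Theorem \ref{t:main}. We use no profile decomposition, perturbation theorem, induction on energy, Lorentz transformation or rigidity theorem. Apart from textbook facts, the inputs are the Strichartz estimates and the sharp Sobolev inequality.

The starting point is that the energy which crosses a graph $t=\phi(x)$, $|\na\phi|\le1$, is at least
\[
\int\frac12|\na v|^2-\frac1{2^*}|v|^{2^*},\qquad v(x)=u(x,\phi(x)).
\]
This is the static energy of $v$ in flat $\R^N$, whatever $\phi$ is. The trapping argument which keeps $\|\na u(t)\|_{L^2}$ below $\|\na W\|_{L^2}$ therefore works on all such graphs (section \ref{s:3}). On a light cone, this bounds the boundary term in the dilation identity. On the hyperboloids $t^2-|x|^2=\tau^2$, it makes the interior term coercive. The result is the Morawetz estimate
\begin{equation}\label{e:mor}
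\int_0^{T_+}\!\!\int_{|x|<t}\frac{|u|^{2^*}}{t}\,dx\,dt<\infty,
\end{equation}
for a cone with any vertex and in either time direction (section \ref{s:4}). In section \ref{s:5} we deduce that the potential energy in the cone tends to zero, both at the vertex and at infinity. In section \ref{s:6} the first limit gives global existence and the second gives scattering. Section \ref{s:2} contains the standard local theory.

\medbreak

Several ingredients are borrowed. The passage from small potential energy to space-time bounds is that of \cite{SS1}, \cite{SS2}, \cite{BS}, \cite{BG}. Trapping on the planes $t=\mathrm{const}$ goes back to Payne--Sattinger \cite{PS}, and in the critical case it is in \cite{KM}. The dilation identity is classical. For its use in focusing problems and its form in self-similar variables, see \cite{AM}, \cite{MZ}, \cite{HZ}, \cite{KSV}. Estimates like \eqref{e:mor} were used in the defocusing case by Nakanishi \cite{Na}. The closest earlier estimate for (CP) is due to Duyckaerts, Jia, Kenig and Merle \cite{DJKM}, who control the flux by a trace theorem and obtain a Morawetz estimate for the derivative in the scaling direction. It holds for all bounded solutions, including $W$, so it cannot give \eqref{e:mor}. The idea of replacing concentration compactness by a Morawetz estimate which is coercive below the ground state is due, for Schr\"odinger equations, to Dodson and Murphy \cite{DM1}, \cite{DM2}. Part ii) is proved by Levine's concavity method, localized as in \cite{KM}, and we claim no novelty for it. What we have not found in the literature is the trapping on curved graphs and its use to obtain \eqref{e:mor}.

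\section{Linear estimates and the Cauchy problem in past sets}\label{s:2}

We write $p=\frac{N+2}{N-2}=2^*-1$, $f(u)=|u|^{p-1}u$, $\Box=\dd_t^2-\Delta$, $\cH=\dot H^1\times L^2$ and $\vec u=(u,\dd_tu)$. Constants $C$ depend only on $N$ unless we say otherwise.

\begin{lem}[Strichartz estimates, \cite{GV}, \cite{KT}]\label{l:str}
Let $2<q\le\infty$ and $\frac1q+\frac Nr=\frac{N-2}2$. Let $J$ be an interval and $t_0\in J$. If $\Box z=h\in L^1(J;L^2)$ and $\vec z(t_0)\in\cH$, then $\vec z\in C(J;\cH)$ and
\[
\sup_{t\in J}\|\vec z(t)\|_{\cH}+\|z\|_{L^q(J;L^r)}\le C_q\bigl(\|\vec z(t_0)\|_{\cH}+\|h\|_{L^1(J;L^2)}\bigr).
\]
\end{lem}

The pair $(p,2p)$ is allowed, because $p\ge\frac73$. From now on we fix $q=\frac94$, so that $2<q<p$, and the corresponding $r$. For $\Omega\subset\R^N\times\R$ we put
\[
\|u\|_{X(\Omega)}=\|\one_\Omega u\|_{L^p_tL^{2p}_x},\qquad
\|u\|_{Y(\Omega)}=\|\one_\Omega u\|_{L^q_tL^r_x},
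\]
and we write $X(J)$ for $X(\R^N\times J)$. By H\"older's inequality,
\begin{equation}\label{e:hol}
\|\one_\Omega f(u)\|_{L^1_tL^2_x}=\|u\|_{X(\Omega)}^p
\le\|\one_\Omega u\|_{L^\infty_tL^{2^*}_x}^{p-q}\,\|u\|_{Y(\Omega)}^q.
\end{equation}

\begin{defin}\label{d:sol}
A solution on an interval $I$ is a function $u$ with $\vec u\in C(I;\cH)$ which belongs to $X(J)$ for each compact $J\subset I$ and satisfies $\Box u=f(u)$ in the sense of Duhamel's formula.
\end{defin}

We have
\begin{equation}\label{e:lip}
\|f(u)-f(v)\|_{L^1_tL^2_x}\le C\bigl(\|u\|_X^{p-1}+\|v\|_X^{p-1}\bigr)\|u-v\|_X.
\end{equation}
Lemma \ref{l:str} and a contraction in $X$ therefore give a unique solution of (CP) on a maximal interval $(-T_-,T_+)$. If $T_+<\infty$, then $\|u\|_{X([0,T_+))}=\infty$. Otherwise $f(u)\in L^1([0,T_+);L^2)$, so $\vec u$ has a limit at $T_+$ and can be continued.

\begin{rem}
In \cite{KM} solutions are required, locally in time, to satisfy $u\in L_{xt}^{2(N+1)/(N-2)}$ and $D_x^{1/2}u\in L_{xt}^{2(N+1)/(N-1)}$. It is well known that this defines the same solutions, and hence the same $T_\pm$. One inclusion follows from the estimates of \cite{GV}, and the other from those estimates and the fractional chain rule of \cite{CW}.
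\end{rem}

The next lemma lets us compute with smooth functions.

\begin{lem}[Approximation]\label{l:app}
Let $u$ be a solution on $J=[a,b]$. There are smooth functions $u^n$ on $\R^N\times J$, with compact support, such that
\[
\vec u^{\,n}\to\vec u\ \text{ in }C(J;\cH),\qquad g^n:=\Box u^n-f(u^n)\to0\ \text{ in }L^1(J;L^2).
\]
\end{lem}

\begin{proof}
Solve $\Box u^n=h^n$, where $h^n\in C_0^\infty$ tends to $f(u)$ in $L^1(J;L^2)$ and the data $\vec u^{\,n}(a)\in C_0^\infty\times C_0^\infty$ tend to $\vec u(a)$ in $\cH$. By Lemma \ref{l:str}, $\vec u^{\,n}\to\vec u$ in $C(J;\cH)$ and $u^n\to u$ in $X(J)$. Now apply \eqref{e:lip}.
\end{proof}

If $U$ is smooth, $g=\Box U-f(U)$ and $e(U)=\frac12U_t^2+\frac12|\na U|^2-\frac1{2^*}|U|^{2^*}$, then
\begin{equation}\label{e:en}
\dd_te(U)-\dv(U_t\na U)=g\,U_t.
\end{equation}
Taking $U=u^n$ shows that the energy of a solution is constant. We denote it by $E$.

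\medbreak

Let $u$ be a maximal solution and let $t_0$ be a time in its interval of existence. We call a relatively open set $\Omega\subset\R^N\times[t_0,T_+)$ a \emph{past set} if, whenever $(x,t)\in\Omega$, it contains all $(x',t')$ with $t_0\le t'\le t$ and $|x'-x|\le t-t'$. Examples are slabs, interiors of backward light cones and exteriors of forward light cones. Let $z$ be the free wave with $\vec z(t_0)=\vec u(t_0)$. By finite speed of propagation for the linear equation, $u-z$ agrees on $\Omega$ with the solution of $\Box\tilde u=\one_\Omega f(u)$ with zero data at $t_0$. Hence
\begin{equation}\label{e:loc}
\|u-z\|_{X(\Omega)}+\|u-z\|_{Y(\Omega)}\le C\|u\|_{X(\Omega)}^p.
\end{equation}

\begin{lem}\label{l:boot}
Let $u$, $z$ and $\Omega$ be as above.
\begin{enumerate}[a$)$]
\item There is $\eps_0=\eps_0(N)>0$ such that if $\|z\|_{X(\Omega)}\le\eps_0$, then $\|u\|_{X(\Omega)}\le2\|z\|_{X(\Omega)}$.
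\item For each $A>0$ there is $\eps_1=\eps_1(N,A)>0$ such that if $\|\vec u(t_0)\|_{\cH}\le A$ and $\|\one_\Omega u\|_{L^\infty_tL^{2^*}_x}\le\eps_1$, then $\|u\|_{X(\Omega)}<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
For $t_0\le T<T_+$, let $\xi(T)$ and $\eta(T)$ be the $X$ and $Y$ norms of $u$ on the past set $\Omega\cap\{t<T\}$. They are finite, continuous in $T$, and zero at $t_0$. By \eqref{e:loc},
\[
\xi\le\|z\|_{X(\Omega)}+C\xi^p,
\]
and a) follows by continuity. In case b), \eqref{e:loc}, \eqref{e:hol} and Lemma \ref{l:str} give
\[
\eta\le CA+C\eps_1^{p-q}\eta^q.
\]
If $\eps_1^{p-q}(2CA)^q<A$, then $\eta$ never reaches $2CA$. By \eqref{e:hol}, $\xi$ is bounded.
\end{proof}

Fix $\varphi\in C_0^\infty(\{|x|<2\})$ with $0\le\varphi\le1$ and $\varphi=1$ for $|x|\le1$, and put $\varphi_R(x)=\varphi(x/R)$.

\begin{lem}[Exterior region]\label{l:ext}
Let $u$ be a maximal solution of $(\mathrm{CP})$ and let $\Omega_R=\{0\le t<T_+,\ |x|>R+t\}$. As $R\to\infty$,
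\[
\|u\|_{X(\Omega_R)}+\sup_{0\le t<T_+}\int_{|x|>R+t}u_t^2+|\na u|^2+|u|^{2^*}\longrightarrow0.
\]
\end{lem}

\begin{proof}
The data $(1-\varphi_{R/2})(u_0,u_1)$ tend to $0$ in $\cH$, by Hardy's inequality and dominated convergence. The free wave with these data equals $z$ on $\Omega_R$. So $\|z\|_{X(\Omega_R)}\to0$, and $\|u\|_{X(\Omega_R)}\to0$ by Lemma \ref{l:boot} a). On $\Omega_R$, $u$ equals the solution of the linear equation with the truncated data and the source $\one_{\Omega_R}f(u)$. By Lemma \ref{l:str}, that solution tends to $0$ in $\cH$, uniformly in $t$.
\end{proof}

\section{Variational estimates on Lipschitz graphs}\label{s:3}

Let $m=\int|\na W|^2$. Since $-\Delta W=W^p$, we have $\int W^{2^*}=m$ and $E((W,0))=m/N$. By the theorem of Aubin \cite{Au} and Talenti \cite{Ta}, $W$ is extremal for the Sobolev inequality. That is,
\begin{equation}\label{e:sob}
\|v\|_{L^{2^*}}^2\le m^{-2/N}\|\na v\|_{L^2}^2,\qquad v\in\dot H^1(\R^N).
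\end{equation}
It follows that
\begin{equation}\label{e:j}
\cE(v):=\int\frac12|\na v|^2-\frac1{2^*}|v|^{2^*}\ \ge\ m\,j\Bigl(\frac{\|\na v\|_{L^2}^2}m\Bigr),
\end{equation}
where $j(\xi)=\frac12\xi-\frac1{2^*}\xi^{2^*/2}$. The function $j$ increases on $[0,1]$ from $0$ to $1/N$.

\begin{defin}
Let $0<\gamma<1$. A solution on $I$ is \emph{$\gamma$-trapped} if $E<m\,j(\gamma)$ and $\|\na u(t)\|_{L^2}^2<\gamma m$ for all $t\in I$.
\end{defin}

This property is invariant under translations and time reversal. For such a solution $\cE(u(t))\ge0$, so $\|u_t\|_{L^2}^2\le2E\le m$ and
\begin{equation}\label{e:bdd}
\|\vec u(t)\|_{\cH}^2\le2m.
\end{equation}

\begin{lem}\label{l:flat}
In case i$)$ of Theorem \ref{t:main}, $u$ is $\gamma$-trapped for some $\gamma$. In case ii$)$, $\|\na u(t)\|_{L^2}^2>m$ for all $t$.
\end{lem}

\begin{proof}
In case i), take $\gamma<1$ so close to $1$ that $\|\na u_0\|_{L^2}^2<\gamma m$ and $E<m\,j(\gamma)$. Since $\cE(u(t))\le E$, \eqref{e:j} shows that the continuous function $\|\na u(t)\|_{L^2}^2$ omits the value $\gamma m$. In case ii) it omits the value $m$, for the same reason.
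\end{proof}

We now run this argument with a family of graphs in place of the planes $t=\mathrm{const}$.

\begin{prop}[Energy trapping on graphs]\label{p:trap}
Let $u$ be $\gamma$-trapped on $J=[a,b]$, and let $u^n$ be as in Lemma \ref{l:app}. For all large $n$ the following holds. If $\phi:\R^N\to J$ is Lipschitz, $|\na\phi|\le1$, and $v(x)=u^n(x,\phi(x))$, then
\begin{equation}\label{e:trap}
\|\na v\|_{L^2}^2<\gamma m.
\end{equation}
Moreover, with $\kappa=\gamma^{\frac2{N-2}}<1$,
\begin{equation}\label{e:pos}
\int|v|^{p-1}\psi^2\le\kappa\int|\na\psi|^2\qquad\text{for all }\psi\in\dot H^1(\R^N).
\end{equation}
\end{prop}

\begin{proof}
Write $U=u^n$ and $g=g^n$. For large $n$ we have $\|\na U(a)\|_{L^2}^2<\gamma m$ and
\[
E':=E\bigl(\vec U(a)\bigr)+\|g\|_{L^1(J;L^2)}\sup_J\|U_t\|_{L^2}<m\,j(\gamma).
\]
For $0\le\theta\le1$ put $\phi_\theta=a+\theta(\phi-a)$ and $v_\theta(x)=U(x,\phi_\theta(x))$. Then $v_\theta$ is Lipschitz with compact support, and $\na v_\theta=\na U+U_t\na\phi_\theta$. Integrating \eqref{e:en} over $\{a<t<\phi_\theta(x)\}$ gives
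\[
\int\bigl(e(U)+U_t\na U\cdot\na\phi_\theta\bigr)(x,\phi_\theta(x))\,dx\le E'.
\]
The integrand equals
\[
\frac12|\na v_\theta|^2-\frac1{2^*}|v_\theta|^{2^*}+\frac12\bigl(1-|\na\phi_\theta|^2\bigr)U_t^2.
\]
Hence $\cE(v_\theta)\le E'<m\,j(\gamma)$, and by \eqref{e:j}, $\|\na v_\theta\|_{L^2}^2\ne\gamma m$. This quantity is continuous in $\theta$ by dominated convergence, and it is less than $\gamma m$ at $\theta=0$. So it is less than $\gamma m$ at $\theta=1$, which is \eqref{e:trap}. Finally, by H\"older's inequality and \eqref{e:sob},
\[
\int|v|^{p-1}\psi^2\le\|v\|_{L^{2^*}}^{p-1}\|\psi\|_{L^{2^*}}^2
\le\Bigl(\frac{\|\na v\|_{L^2}^2}m\Bigr)^{\frac2{N-2}}\|\na\psi\|_{L^2}^2.\qedhere
\]
\end{proof}

\section{Decay in light cones. Part 1: Self-similar variables and the Morawetz estimate}\label{s:4}

In this section $u$ is a $\gamma$-trapped solution on an interval $I\subset(0,\infty)$, and $B$ is the unit ball of $\R^N$. In the cone $|x|<t$ we set
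\[
y=\frac xt\in B,\qquad s=\log t\in\Sigma:=\log I,\qquad w(y,s)=t^{\frac{N-2}2}u(x,t),
\]
\begin{equation}\label{e:Z}
Z=\dd_sw+\frac12w=t^{\frac{N-2}2}\Bigl(t\,u_t+x\cdot\na u+\frac{N-1}2u\Bigr).
\end{equation}
We shall use the quantities
\begin{align*}
Q(w)&=\int_B|\na w|^2-(y\cdot\na w)^2+\frac{N^2-1}4w^2\,dy,\\
M(s)&=\int_BZ^2\,dy+Q(w(s)),\\
V(s)&=\int_B|w|^{2^*}dy=\int_{|x|<t}|u(x,t)|^{2^*}dx,\\
\tilde E(s)&=\frac12M(s)-\frac1{2^*}V(s).
\end{align*}
Note that $Q$, $M$ and $V$ are non-negative. By scaling and the Sobolev and H\"older inequalities,
\begin{equation}\label{e:wb}
\|w(s)\|_{H^1(B)}+\|Z(s)\|_{L^2(B)}\le C\|\vec u(t)\|_{\cH}.
\end{equation}
By \eqref{e:bdd}, the functions $M$, $V$, $\tilde E$ are thus bounded by $C$, and they are continuous in $s$.

In the next two proofs we put $a=e^{s_1}$, $b=e^{s_2}$, and replace $u$ by the approximation $U=u^n$ on $[a,b]$ given by Lemma \ref{l:app}, with $n$ large and $g=g^n$. This is legitimate because, by \eqref{e:wb}, the functions $M$, $V$, $\tilde E$ of $u^n$ converge uniformly on $[s_1,s_2]$ to those of $u$.

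\begin{lem}[Dilation identity]\label{l:dil}
For $s_1<s_2$ in $\Sigma$,
\[
0\le\tilde E(s_2)-\tilde E(s_1)+\frac12\int_{s_1}^{s_2}(M-V)\,ds\le C.
\]
\end{lem}

\begin{proof}
Let $D=\dd_s+\frac12$ and $\Lambda=y\cdot\na+\frac{N-1}2$. Acting on $w$, the operator $t\dd_t$ becomes $D-\Lambda$. So $t^2\dd_t^2$ becomes
\[
(D-\Lambda)(D-\Lambda-1)=D^2-(2\Lambda+1)D+\Lambda(\Lambda+1).
\]
We have $Dw=Z$ and $\Lambda(\Lambda+1)w=\dv\bigl((y\cdot\na w)y\bigr)+\frac{N^2-1}4w$. The equation $\Box U=f(U)+g$ therefore reads
\begin{multline*}
\dd_sZ+\frac12Z-(2y\cdot\na Z+NZ)\\
-\dv\bigl(\na w-(y\cdot\na w)y\bigr)+\frac{N^2-1}4w=f(w)+G,
\end{multline*}
where $G=t^{\frac{N+2}2}g$. Multiply by $Z=\dd_sw+\frac12w$ and integrate over $B$. We have $Z(2y\cdot\na Z+NZ)=\dv(yZ^2)$, and the field $\na w-(y\cdot\na w)y$ is tangent to $\dd B$. We obtain
\[
\frac12M'+\frac12M-\int_{\dd B}Z^2=\frac1{2^*}V'+\frac12V+\int_BGZ,
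\]
that is,
\begin{equation}\label{e:dil}
\tilde E'+\frac12(M-V)=\int_{\dd B}Z^2+\int_BGZ.
\end{equation}
Integrate from $s_1$ to $s_2$. Since $\int_{s_1}^{s_2}\|G\|_{L^2(B)}ds\le\|g\|_{L^1([a,b];L^2)}$, the contribution of the last term tends to $0$ as $n\to\infty$.

The boundary term is non-negative. To bound it, let $\phi(x)=\min(\max(|x|,a),b)$ and $v(x)=U(x,\phi(x))$. On the cone $|x|=t$, $a<t<b$, \eqref{e:Z} gives $Z=t^{\frac{N-2}2}(x\cdot\na v+\frac{N-1}2v)$. By Hardy's inequality and \eqref{e:trap},
\[
\int_{s_1}^{s_2}\!\!\int_{\dd B}Z^2
=\int_{a<|x|<b}\Bigl(x\cdot\na v+\frac{N-1}2v\Bigr)^2\frac{dx}{|x|^2}
\le C\|\na v\|_{L^2}^2\le Cm.\qedhere
\]
\end{proof}

The Sobolev inequality at a fixed time does not compare $V$ with $M$ in the way we need, because $Q$ degenerates at $\dd B$. We compare their integrals in $s$ instead, by slicing the cone along hyperboloids.

\begin{lem}[Coercivity]\label{l:coer}
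For $s_1<s_2$ in $\Sigma$,
\[
\int_{s_1}^{s_2}V\,ds\le\kappa\int_{s_1}^{s_2}M\,ds+C.
\]
\end{lem}

\begin{proof}
As $V$ is bounded, we may assume $s_2-s_1>2$. Take $\chi\in C_0^\infty((s_1,s_2))$ with $0\le\chi\le1$, $|\chi'|\le2$, and $\chi=1$ on $[s_1+1,s_2-1]$. Put
\[
\zeta=\chi(s)w,\qquad \psi(x,t)=t^{-N/2}\zeta(y,s)=\chi(\log t)\,\frac{U(x,t)}t.
\]
Extended by zero, $\psi$ is smooth with compact support in $\R^N\times(a,b)$.

For $\tau>0$ let $\phi_\tau(x)=\sqrt{\tau^2+|x|^2}$. Its gradient is $x/\phi_\tau$, which is $y$ on the graph of $\phi_\tau$. Apply \eqref{e:pos} with $\phi=\min(\max(\phi_\tau,a),b)$ and the test function $\psi(x,\phi_\tau(x))$. Since $\phi=\phi_\tau$ on the support of this function, we get
\[
\int\bigl(|U|^{p-1}\psi^2\bigr)(x,\phi_\tau(x))\,dx\le\kappa\int|\na\psi+y\psi_t|^2(x,\phi_\tau(x))\,dx.
\]
Multiply by $\tau$ and integrate over $\tau>0$. For fixed $x$, the variable $t=\phi_\tau(x)$ runs over $(|x|,\infty)$, and $\tau\,d\tau=t\,dt$. Hence
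\begin{equation}\label{e:hyp}
\iint_{|x|<t}|U|^{p-1}\psi^2\,t\,dx\,dt\le\kappa\iint_{|x|<t}|\na\psi+y\psi_t|^2\,t\,dx\,dt.
\end{equation}
We return to self-similar variables. We have $t\,dx\,dt=t^{N+2}dy\,ds$ and $|U|^{p-1}\psi^2=t^{-N-2}\chi^2|w|^{2^*}$. Also, since $|y|\le1$,
\begin{align*}
|\na\psi+y\psi_t|^2&\le|\na\psi|^2-(y\cdot\na\psi)^2+(\psi_t+y\cdot\na\psi)^2\\
&=t^{-N-2}\Bigl(|\na\zeta|^2-(y\cdot\na\zeta)^2+\bigl(\dd_s\zeta-\tfrac N2\zeta\bigr)^2\Bigr).
\end{align*}
In the last square we use
\[
\bigl(\dd_s\zeta-\tfrac N2\zeta\bigr)^2=\bigl(\dd_s\zeta+\tfrac12\zeta\bigr)^2+\frac{N^2-1}4\zeta^2-\frac{N+1}2\dd_s(\zeta^2),
\]
whose last term has zero integral in $s$. Thus \eqref{e:hyp} gives
\[
\int_{s_1}^{s_2}\chi^2V\,ds\le\kappa\int_{s_1}^{s_2}\Bigl(\int_B\bigl(\dd_s\zeta+\tfrac12\zeta\bigr)^2dy+Q(\zeta)\Bigr)ds.
\]
On $[s_1+1,s_2-1]$ the two integrands are $V$ and $M$. On the two remaining unit intervals they are bounded by $C$, as is $V$, by \eqref{e:wb}. The lemma follows.
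\end{proof}

\begin{thm}[Morawetz estimate]\label{t:mor}
If $u$ is $\gamma$-trapped on $I\subset(0,\infty)$, then
\[
\int_\Sigma(M+V)\,ds\le\frac C{1-\kappa}.
\]
In particular, \eqref{e:mor} holds in case i$)$ of Theorem \ref{t:main}.
\end{thm}

\begin{proof}
Since $\tilde E$ is bounded, Lemma \ref{l:dil} gives $\int_{s_1}^{s_2}(M-V)\le C$. Adding Lemma \ref{l:coer}, we find $(1-\kappa)\int_{s_1}^{s_2}M\le C$. Lemma \ref{l:coer} then bounds $\int_{s_1}^{s_2}V$. The constants do not depend on $s_1$ and $s_2$.
\end{proof}

\section{Decay in light cones. Part 2: From time averages to all times}\label{s:5}

Theorem \ref{t:mor} makes $V$ small at most times, and we need it small at all times. For this we use a Sobolev inequality for the degenerate form $Q$. What matters is that the exponent in it exceeds $1$. The proof is the usual device of stretching one direction.

\begin{lem}\label{l:ani}
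If $\|w\|_{H^1(B)}\le A$ and $Q(w)\le1$, then
\[
\int_B|w|^{2^*}\le C_A\,Q(w)^{\frac{N-1}{N-2}}.
\]
\end{lem}

\begin{proof}
Write $Q=Q(w)$. We may assume $Q>0$. In polar coordinates $y=\rho\omega$,
\[
|\na w|^2-(y\cdot\na w)^2=(1-\rho^2)(\dd_\rho w)^2+\rho^{-2}|\na_\omega w|^2.
\]
Hence $\|w\|_{L^{2^*}(\rho<1/2)}^2\le CQ$ by the Sobolev inequality. On the shell $S=\{\frac12<\rho<1\}$ we have $\int_Sw^2+|\na_\omega w|^2\le CQ$ and $\int_S(\dd_\rho w)^2\le A^2$.

Let $L\ge1$ be an integer. The embedding $H^1\subset L^{2^*}$ holds on the cylinder $(0,L)\times\mathbb S^{N-1}$ with a constant independent of $L$. Indeed, one adds the inequalities on the $L$ pieces of unit length and uses $2^*\ge2$. Apply this embedding to $(\sigma,\omega)\mapsto w\bigl((1-\frac\sigma{2L})\omega\bigr)$. The result is
\[
L^{1-\frac2N}\|w\|_{L^{2^*}(S)}^2\le C\bigl(L^{-1}A^2+LQ\bigr).
\]
Choose $L$ with $Q^{-1/2}\le L\le2Q^{-1/2}$. Then $\|w\|_{L^{2^*}(B)}^2\le C_AQ^{1-\frac1N}$. Raising this to the power $\frac N{N-2}$ gives the lemma.
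\end{proof}

\begin{prop}\label{p:dec}
Let $0<T<\infty$.
\begin{enumerate}[a$)$]
\item If $u$ is $\gamma$-trapped on $(0,T]$, then $\int_{|x|<t}|u(x,t)|^{2^*}dx\to0$ as $t\downarrow0$.
\item If $u$ is $\gamma$-trapped on $[T,\infty)$, then $\int_{|x|<t}|u(x,t)|^{2^*}dx\to0$ as $t\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
In both cases $\Sigma$ is a half-line, and all limits below are taken at its infinite end. By Lemma \ref{l:dil}, the function
\[
\tilde E(s)+\frac12\int_{\log T}^s(M-V)
\]
is monotone and bounded, so it has a limit. By Theorem \ref{t:mor}, $M$ and $V$ are integrable on $\Sigma$. Therefore $\tilde E$ has a limit. Since $\tilde E$ is also integrable, $\tilde E\to0$.

We have $Q(w)\le M$. By Lemma \ref{l:ani}, \eqref{e:wb} and \eqref{e:bdd}, there is $\mu=\mu(N)\in(0,1]$ such that $M\le\mu$ implies $V\le\frac12M$. Since $M\le2\tilde E+V$,
\begin{equation}\label{e:gap}
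M(s)\le\mu\quad\Longrightarrow\quad2V(s)\le M(s)\le4\tilde E(s).
\end{equation}
Let $\Sigma'\subset\Sigma$ be a half-line on which $4\tilde E<\mu$. By \eqref{e:gap}, $M$ omits the value $\mu$ on $\Sigma'$. As $M$ is continuous and integrable, $M<\mu$ on all of $\Sigma'$. Then \eqref{e:gap} gives $V\le2\tilde E\to0$.
\end{proof}

\section{Main Theorem}\label{s:6}

By time reversal, it is enough to prove Theorem \ref{t:main} for positive times.

\begin{proof}[Proof of Theorem \ref{t:main} i$)$]
By Lemma \ref{l:flat}, $u$ is $\gamma$-trapped. In view of \eqref{e:bdd}, we use Lemma \ref{l:boot} b) with $A=\sqrt{2m}$.

\medbreak\noindent\emph{Global existence.} Suppose that $T=T_+<\infty$, and fix $x_0\in\R^N$. For $0\le t_0<T$ and $\delta\ge0$ consider the past sets
\[
K_\delta(t_0)=\{(x,t):t_0\le t<T,\ |x-x_0|<T-t+\delta\}.
\]
Proposition \ref{p:dec} a), applied to $u(x_0+x,T-t)$, gives
\[
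\int_{|x-x_0|<T-t}|u(x,t)|^{2^*}dx\to0\qquad\text{as }t\uparrow T.
\]
By Lemma \ref{l:boot} b), $\|u\|_{X(K_0(t_0))}$ is finite for $t_0$ close to $T$. It then tends to $0$ as $t_0\uparrow T$. By \eqref{e:loc}, we can fix $t_0$ so that the free wave $z$ with data $\vec u(t_0)$ at time $t_0$ satisfies $\|z\|_{X(K_0(t_0))}<\eps_0$. Since $z\in X(\R)$, dominated convergence gives $\delta>0$ with $\|z\|_{X(K_\delta(t_0))}<\eps_0$. By Lemma \ref{l:boot} a), $\|u\|_{X(K_\delta(t_0))}<\infty$. As $u\in X([0,t_0])$, we conclude that $u$ has finite $X$ norm on $\{|x-x_0|<\delta\}\times[0,T)$.

By Lemma \ref{l:ext}, there is $R$ such that $u$ also has finite $X$ norm on $\{|x|>R+T\}\times[0,T)$. Finitely many of the balls $\{|x-x_0|<\delta\}$ cover $\{|x|\le R+T\}$. Hence $\|u\|_{X([0,T))}<\infty$, which contradicts $T_+<\infty$.

\medbreak\noindent\emph{The space-time bound.} Let $\eps>0$. By Lemma \ref{l:ext} there is $R>0$ such that $\int_{|x|>R+t}|u|^{2^*}\le\eps$ for all $t\ge0$. By Proposition \ref{p:dec} b), applied to $u(x,t-R)$ on $[R,\infty)$, we have $\int_{|x|<R+t}|u|^{2^*}\to0$. Thus
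\[
\|u(t)\|_{L^{2^*}(\R^N)}\to0\qquad\text{as }t\to+\infty.
\]
Lemma \ref{l:boot} b), with $\Omega=\R^N\times[t_0,\infty)$ and $t_0$ large, now gives $\|u\|_{X([0,\infty))}<\infty$. So $f(u)\in L^1([0,\infty);L^2)$. It remains to apply Lemma \ref{l:str} with both exponents equal to $\frac{2(N+1)}{N-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} ii$)$]
Suppose that $T_+=+\infty$. Put
\[
\alpha=\frac{N-1}{N-2}>1,\qquad c_0=2^*\Bigl(\frac mN-E\Bigr)>0.
\]
By conservation of energy and Lemma \ref{l:flat},
\begin{align*}
\int u_t^2-|\na u|^2+|u|^{2^*}&=2\alpha\int u_t^2+\frac2{N-2}\int|\na u|^2-2^*E\\
&\ge2\alpha\int u_t^2+c_0.
\end{align*}
Let $P_R(t)=\int\varphi_Ru^2$. Lemma \ref{l:app} shows that $P_R$ is $C^2$, with $P_R'=2\int\varphi_Ruu_t$ and
\[
P_R''=2\int\varphi_R\bigl(u_t^2-|\na u|^2+|u|^{2^*}\bigr)+\int u^2\Delta\varphi_R.
\]
The last term is at most $C\|u(t)\|_{L^{2^*}(|x|>R)}^2$ in absolute value. For $0\le t\le R/2$, the set $\{|x|>R\}$ lies in $\{|x|>R/2+t\}$. So by Lemma \ref{l:ext}, for all large $R$,
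\[
P_R''\ge4\alpha\int u_t^2+c_0\qquad\text{on }[0,R/2].
\]
Let $\beta=\frac{c_0}{4\alpha-2}$, $\lambda=\frac{\alpha-1}2$ and $\Psi(t)=P_R(t)+\beta(t+\lambda R)^2>0$. On $[0,R/2]$ we have
\[
\Psi''\ge4\alpha\Bigl(\int u_t^2+\beta\Bigr),\qquad(\Psi')^2\le4\Psi\Bigl(\int u_t^2+\beta\Bigr),
\]
the second by Cauchy--Schwarz. Hence $\Psi\Psi''\ge\alpha(\Psi')^2$, which says that $\Psi^{1-\alpha}$ is concave. This function is positive at $R/2$, and so is its tangent line at $0$. Therefore
\begin{equation}\label{e:tan}
(\alpha-1)\frac R2\,\Psi'(0)<\Psi(0).
\end{equation}
Now $R^{-2}\varphi_Ru_0^2\le4u_0^2/|x|^2$. By Hardy's inequality and dominated convergence, $P_R(0)=o(R^2)$, and then $|P_R'(0)|\le2P_R(0)^{1/2}\|u_1\|_{L^2}=o(R)$. Dividing \eqref{e:tan} by $R^2$ and letting $R\to\infty$, we get $(\alpha-1)\beta\lambda\le\beta\lambda^2$. This is false for $\lambda=\frac{\alpha-1}2$.
\end{proof}

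We close with the usual consequence of part i).

\begin{cor}
In case i$)$ of Theorem \ref{t:main} there are finite energy free waves $z_\pm$ such that $\|\vec u(t)-\vec z_\pm(t)\|_{\cH}\to0$ as $t\to\pm\infty$.
\end{cor}

\begin{proof}
We showed that $f(u)\in L^1(\R;L^2)$. The free wave group is unitary on $\cH$, so the integral in Duhamel's formula converges in $\cH$ at $\pm\infty$.
\end{proof}

\begin{rem}
Kenig and Merle also record, as a corollary of their method, that the space-time norm in i) is bounded in terms of $E((W,0))-E$ alone. That statement is not part of Theorem \ref{t:main}, and we do not reprove it. The bound in Theorem \ref{t:mor} is uniform in this sense, but the rates in Lemma \ref{l:ext} and Proposition \ref{p:dec} depend on the solution.
\end{rem}

\end{document}
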